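\documentclass[10pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Primes}{\mathcal{P}}
\newcommand{\Bx}{\mathcal{B}}
\newcommand{\bits}{\{0,1\}}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\numberwithin{equation}{section}

\title[The greatest common divisor in sublinear depth]{Uniform circuits of sublinear depth for the greatest common divisor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the greatest common divisor of two $n$-bit integers, together with B\'ezout coefficients, can be computed by logspace-uniform Boolean circuits of fan-in two, polynomial size and depth $n/(\log n)^{1/4-o(1)}$. To our knowledge this is the first deterministic construction with depth $o(n)$. It uses a Nisan--Wigderson generator but no hardness assumption.
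\end{abstract}


\maketitle

\section{Introduction}

\subsection{The depth of the greatest common divisor and a brief summary of results}

By a \emph{circuit} we mean a Boolean circuit with AND, OR and NOT gates of fan-in at most two. A family of circuits is \emph{uniform} if its $n$th member can be written down in space $O(\log n)$. The depth of such a family measures parallel time when every bit operation is paid for.

Sums, products and quotients of $n$-bit integers have uniform circuits of depth $O(\log n)$ \cite{BCH,HAB}, and the greatest common divisor of two polynomials over a field can be found in polylogarithmic arithmetic depth \cite{BGH}. Whether the greatest common divisor of two integers can be found in polylogarithmic depth is a well-known open problem \cite{GHR}. Even the first step towards it appears to have been missing: is there a uniform family of polynomial size and depth $o(n)$? Depth $O(n)$ has been known since the 1980s. The faster algorithms found since then either use random bits or run on a stronger machine.

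We answer this question affirmatively, saving a power of $\log n$. The proof plays two algorithms against each other. The first looks up many steps of a binary Euclidean algorithm at once in a table. It is fast if the table has a shallow circuit. The second replaces the two numbers by random linear combinations and divides out small primes. It is fast if its random bits can be dispensed with. We feed the second algorithm with bits generated from the table of the first. Each time those bits fail, we use the failure to compress the table. After a few failures we hold a shallow circuit for the table, and we switch to the first algorithm.

\subsection{Earlier parallel algorithms}

The linear bound comes from the plus-minus algorithm, whose decisions depend only on the lowest bits of the two numbers and on a counter.

\begin{thm}[Brent and Kung \cite{BK}]\label{thm:BK}
The greatest common divisor of two $n$-bit integers can be computed in time $O(n)$ by a systolic array of $O(n)$ finite-state cells.
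\end{thm}

Kannan, Miller and Rudolph \cite{KMR} obtained sublinear time on a parallel random access machine with concurrent reads and writes (CRCW PRAM). Their bound was improved by performing about $\log n$ plus-minus steps with one table lookup.

\begin{thm}[Chor and Goldreich \cite{CG}]\label{thm:CG}
For every $\epsilon>0$, the greatest common divisor can be computed on a CRCW PRAM in time $O(n/\log n)$ with $n^{1+\epsilon}$ processors.
\end{thm}

Other algorithms with this running time appear in \cite{Sorenson94,Sedjelmaci}. In a circuit, however, reading a general table with $\ell$ address bits takes depth of order $\ell$. This cancels the gain, so that Theorem \ref{thm:CG} gives the same depth as Theorem \ref{thm:BK}.

A different source of speed is that a random integer is occasionally divisible by many small primes.

\begin{thm}[Adleman and Kompella \cite{AK}]\label{thm:AK}
The greatest common divisor has probabilistic circuits of depth $O(\log^2 n)$ and size $\exp(O(\sqrt{n\log n}))$.
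\end{thm}

\begin{thm}[Sorenson \cite{Sorenson10}]\label{thm:Sorenson}
For every $\epsilon>0$, a randomized PRAM with exclusive reads and writes and $O(n^{6+\epsilon})$ processors computes the greatest common divisor with probability $1-o(1)$ in time $O(n\log\log n/\log n)$.
\end{thm}

\subsection{New results}

Logarithms are to base $2$ throughout.

\begin{thm}\label{thm:main}
There is a uniform family of circuits of size $n^{O(1)}$ and depth
\[
O\left( \frac{n\,(\log\log n)^{3/4}}{(\log n)^{1/4}}\right)
\]
which, given positive integers $a,b<2^n$, computes $g=\gcd(a,b)$ and integers $A,B$ with $Aa+Bb=g$.
\end{thm}

Since division has logarithmic depth, the following is immediate.

\begin{cor}
The same bounds hold for testing coprimality, for inverting a unit modulo an $n$-bit integer, and for reducing a fraction to lowest terms.
\end{cor}

The saving in Theorem \ref{thm:main} is smaller than the randomized saving in Theorem \ref{thm:Sorenson}. We do not improve Theorem \ref{thm:CG} in its own model, and we cannot reach depth $n^{1-\epsilon}$. The three ingredients of the proof, Theorems \ref{thm:density} and \ref{thm:compress} and Proposition \ref{prop:cleanup}, are stated in the next section.

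\section{Background}\label{section:background}

We use the following standard facts without further comment.
\begin{enumerate}
\item Division with remainder of $t$-bit integers, and the sum and product of $t$ such integers, have uniform circuits of size $t^{O(1)}$ and depth $O(\log t)$ \cite{BCH,HAB}. So does selecting the first marked entry from a list of total length $t$.
\item A Turing machine computation of $t$ steps has a uniform circuit of size $t^{O(1)}$ and depth $O(t)$. The word \emph{time} will refer to such sequential computations.
\item A formula of depth $d$ in $t$ variables can be evaluated in depth $O(d+\log t)$ and size $2^{O(d)}t^{O(1)}$, even when the formula is part of the input. One writes it as a full binary tree with programmable gates and leaves.
\end{enumerate}

It is convenient to allow loops and branches. A \emph{program} is a fixed flowchart with finitely many registers of length $n^{O(1)}$. Each instruction applies a uniform circuit of polynomial size, with an explicit depth bound, to the registers, and may branch on one bit of the result. The \emph{cost} of a run is the sum of the depth bounds of the instructions executed.

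\begin{lemma}\label{lemma:program}
If every run of a program costs at most $\Delta(n)\le n^{O(1)}$, where $\Delta$ is computable in space $O(\log n)$, then its output has uniform circuits of polynomial size and depth $O(\Delta(n))$.
\end{lemma}

\begin{proof}
Give each gate of each instruction a memory cell, which is recomputed from its inputs at every tick of a clock. Give each instruction a chain of cells as long as its depth bound, along which a token advances one cell per tick. The registers stay fixed until the token reaches the end of its chain. By then the outputs of that instruction are correct, so they are copied into the registers and the token passes to the next instruction. As there are boundedly many instructions, a tick has constant depth. Concatenate $O(\Delta(n))$ ticks.
\end{proof}

Fix a small rational $\epsilon_0>0$, assume that $n$ is large, and put
\begin{gather*}
D=\left\lfloor \sqrt{\epsilon_0\lceil\log n\rceil\lceil\log\log n\rceil}\right\rfloor,\qquad u=\left\lfloor \frac{D}{\lceil \log D\rceil}\right\rfloor,\qquad G=uD,\\
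N=16G,\qquad m=2(N+5D),\qquad \ell=\lceil D^{3/2}\rceil .
\end{gather*}
Then $G\sim 2\epsilon_0\log n$ and $D\log\ell<\ell<G$, while $2^D$ grows faster than any power of $\log n$. Several sequential computations below take time $2^{O(G)}$ with an absolute implied constant. We choose $\epsilon_0$ so that each of them takes time at most $\sqrt n$.

Let $\Primes$ be the set of primes in $(2^D,2^{D+1}]$, and let $\Pi$ be their product. By the prime number theorem $|\Primes|\ge 2^D/D$.

Let $(x,y)$ be a pair of integers. If $\gcd(y,2^N)$ does not divide $x$, we first interchange $x$ and $y$. There is then a least $\gamma\ge0$ with $x\equiv\gamma y \pmod{2^N}$, which Newton iteration finds in depth $O(\log^2N)$. Define
\begin{align*}
\Lambda&=\{(r,s)\in\Z^2: \gamma r+s\equiv 0 \pmod{2^N}\},\\
\Bx&=\{(r,s)\in\Lambda: 0\le r<2^N,\ 0\le s<2^{N+5D}\}.
\end{align*}
Thus $2^N$ divides $rx+sy$ for all $(r,s)\in\Lambda$. A point of $\Bx$ is specified by $r$ and $\lfloor s/2^N\rfloor$, so strings in $\bits^m$ correspond bijectively to pairs of points $(r,s),(r',s')\in\Bx$. We call a string \emph{good for $(x,y)$} if $rs'-r's\ne0$ and each of $rx+sy$ and $r'x+s'y$ is divisible by at least $u$ primes of $\Primes$. This depends only on $x$ and $y$ modulo $2^N\Pi$. Given these residues, it can be decided in depth $O(D)$ and size $2^{O(D)}$.

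For a good string, let $S$ and $S'$ be the products of the $u$ smallest primes of $\Primes$ dividing the two numbers. The corresponding \emph{round} is the substitution
\begin{equation}\label{eq:round}
(x,y)\longmapsto\left(\frac{rx+sy}{2^NS},\ \frac{r'x+s'y}{2^NS'}\right).
\end{equation}
Since $S,S'>2^G$, a round multiplies $\max(|x|,|y|)$ by at most $2^{5D+1-G}\le 2^{-G/2}$. This is a $2$-adic version of the reduction used in \cite{AK,Sorenson10}. Good strings are plentiful unless a much larger gain is available.

\begin{thm}\label{thm:density}
Let $v=(v_1,v_2)$ be a shortest nonzero vector of $\Lambda$. If fewer than half of the primes of $\Primes$ divide $v_1x+v_2y$, then the proportion of strings that are good for $(x,y)$ is at least $2^{-5D}$.
\end{thm}

A \emph{test} is a formula in $m$ variables, of depth $O(D)$, that accepts a proportion at least $2^{-5D}$ of all strings. A \emph{table} is a Boolean function given by the list of its values. A \emph{projection} is a map between Boolean cubes each of whose coordinates is a constant, a variable, or the negation of a variable.

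\begin{thm}\label{thm:compress}
Let $T$ be a table in $\lambda$ variables, where $128D\le\lambda\le\ell$. In time $2^{O(\ell)}$ one can compute a list $H(T)$ of $2^{O(\ell)}$ strings in $\bits^m$ with the following property. Given $T$ and a test $C$ that rejects every string of $H(T)$, one can compute in time $2^{O(G)}$ a table $T'$ in at most $\lambda/2$ variables, a formula $\Phi$ of depth $O(D)$, and projections $\pi_1,\dots,\pi_K$ such that
\begin{equation}\label{eq:compress}
T(w)=\Phi\bigl(T'(\pi_1w),\dots,T'(\pi_Kw)\bigr)\quad\text{for all } w\in\bits^\lambda .
\end{equation}
\end{thm}

A round can change the greatest common divisor, but only at primes dividing certain known short integers. The last ingredient undoes these changes.

\begin{prop}\label{prop:cleanup}
Suppose we are given positive integers $a,b$, integers $A,B$, and a list $R$ of positive integers of $(\log n)^{O(1)}$ bits each, of total length $n^{O(1)}$. Suppose that $Z=Aa+Bb$ is nonzero and that every prime factor of $Z/\gcd(a,b)$ divides a member of $R$. Then $\gcd(a,b)$ and B\'ezout coefficients for it can be computed by uniform circuits of polynomial size and depth $(\log n)^{O(1)}$.
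\end{prop}

\section{A brief digression on hardness and randomness}

A random list of $2^{O(D)}$ strings contains a good string for every pair to which Theorem \ref{thm:density} applies. We cannot find such a list by exhaustive search, because the number of pairs of residues modulo $\Pi$ is superpolynomial in $n$.

The list $H(T)$ is instead assembled from known parts. It is the generator of Nisan and Wigderson \cite{NW}, combined with the low-degree encoding of \cite{BFNW} and the derandomized XOR construction of \cite{Impagliazzo,IW97}. We analyze it by adding noise, in the manner of \cite{STV}, and by Impagliazzo's boosting argument \cite{Impagliazzo}. The idea of applying the generator again to the smaller tables produced by its analysis is due to Impagliazzo, Shaltiel and Wigderson \cite{ISW}. We give a full proof of Theorem \ref{thm:compress} because we need a reconstruction that is deterministic and has depth $O(D)$.

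That the failure of a generator can be turned into an algorithm for the function behind it is the theme of \cite{IW98}. The closest precedent we know is the work of Pyne, Raz and Zhan \cite{PRZ}, whose logspace algorithm either derandomizes a given computation or prints a small circuit for the supposedly hard function. There the second outcome refutes an assumption. Here the function is the table of Chor and Goldreich, so either outcome speeds up the same computation. We need no assumption, and we do not learn whether that table is hard.

\section{Proof of Theorem \ref{thm:density}}

Write $L(r,s)=rx+sy$, and let $w$ be uniformly distributed on $\Bx$. The lattice $\Lambda$ has determinant $2^N$, so $|v|\le 2^{N/2+1}$ by Minkowski's theorem.

We first show that the distribution of $w$ is almost invariant under translation by $v$. Each value of $r$ occurs $2^{5D}$ times in $\Bx$. If $e=\gcd(\gamma,2^N)$, then the values of $s$ that occur are the multiples of $e$, each occurs $e$ times, and $e$ divides $v_2$. Hence at most $2^{5D}|v_1|+|v_2|$ points of $\Bx$ leave $\Bx$ when $v$ is added. As $|\Bx|=2^{N+5D}$, the total variation distance between $w$ and $w+v$ is at most $2^{2-N/2}=2^{2-8G}$.

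Let $S\le 2^{3G}$ be coprime to $L(v)$. Exactly one of the numbers $L(w+jv)$, $0\le j<S$, is divisible by $S$. Therefore
\begin{equation}\label{eq:equi}
\left|\Pr\bigl(S\text{ divides }L(w)\bigr)-\frac1S\right|\le S\,2^{2-8G}\le\frac{2^{2-2G}}{S}.
\end{equation}

From the primes of $\Primes$ that do not divide $L(v)$, form $u$ disjoint groups of at least $2^D/(3uD)$ primes each. Let $\mu_j$ be the sum of the reciprocals of the $j$th group, so that $\mu_j\ge 1/(6uD)\ge 2/D^2$. Let $X_j$ be the number of primes of the $j$th group dividing $L(w)$, and let $X=X_1\cdots X_u$. A product of at most $2u$ primes of $\Primes$ is at most $2^{3G}$, so \eqref{eq:equi} gives
\[
\E X\ge(1-2^{2-2G})\prod_j\mu_j,\qquad \E X^2\le(1+2^{2-2G})\prod_j(\mu_j+\mu_j^2).
\]
By the Cauchy--Schwarz inequality,
\[
\Pr(X>0)\ge\frac12\prod_j\frac{\mu_j}{1+\mu_j}\ge\frac12D^{-2u}\ge2^{-2D-1}.
\]
Thus two independent points $(r,s),(r',s')$ both satisfy the divisibility condition with probability at least $2^{-4D-2}$.

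If $r\neq0$, then for each $r'$ at most one $s'$ satisfies $rs'=r's$. So the determinant vanishes with probability at most $2^{-N}+2^{-5D}$, and the proportion of good strings is at least
\[
2^{-4D-2}-2^{-N}-2^{-5D}\ge2^{-5D}.
\]

\section{Proof of Theorem \ref{thm:compress}}

Put $\delta=\lambda^{-3}$, $k=2^{6D}$, $M=mk$ and $\eta=2^{-5D-1}/M$. Note that $M\le2^{7D}$, that $1/\eta$ is an integer, and that $m$ and $1/\delta$ are $D^{O(1)}$.

\textbf{Step 1: encoding the table.}
Let $h$ be the power of $2$ with $\lambda\le h<2\lambda$. Let $\F$ be the field with $h^3$ elements, written as bit strings in a basis over $\F_2$ that begins with $1$. Let $V\subset\F$ be the span of the first $\log h$ basis vectors, and let $d=\lceil\lambda/\log h\rceil$. Padding with zeros identifies $\bits^\lambda$ with a subset of $V^d$. By interpolation there is a polynomial $P$ on $\F^d$, of degree less than $h$ in each variable, that agrees with $T$ on this subset. Its total degree is less than $h^2$.

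For $p\in\F^d$ and an index $i$ of $\lceil\log(3\log h)\rceil$ bits, let $f(p,i)$ be the $i$th bit of $P(p)$, or $0$ if there is no such bit. Then $f$ is a table in $L$ variables, where $\lambda\le L\le4\lambda$. We write $\varphi=(-1)^f$.

\textbf{Step 2: the list.}
Choose sets $I_1,\dots,I_M\subset\{1,\dots,2^{20}L\}$ of size $L$, any two of which share at most $\lambda/4$ elements. A random set of size $L$ meets a given one in more than $\lambda/4$ elements with probability at most $2^L2^{-5\lambda}\le2^{-\lambda}$. Since $M\le 2^\lambda$, greedy search finds these sets in time $2^{O(\lambda)}$.

Identify $\bits^L$ additively with the field of $2^L$ elements, and fix distinct elements $\theta_1,\dots,\theta_M$ of it. A \emph{seed} is a triple $(\xi,\alpha,\beta)$ with $\xi\in\bits^{2^{20}L}$ and $\alpha,\beta\in\bits^L$. It determines points
\[
z_i=\xi|_{I_i}+\alpha+\theta_i\beta,\qquad 1\le i\le M.
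\]
For a random seed these are uniform and pairwise independent. Divide the $M$ bits $f(z_i)$ into $m$ blocks of length $k$ and take the parity of each block. This gives a string in $\bits^m$, and $H(T)$ is the list of these strings over all seeds.

From now on $C$ is a test that rejects all of $H(T)$. Let $\widehat C$ be the formula in $M$ variables that takes block parities and then applies $C$. It has depth $O(D)$.

\textbf{Step 3: predicting $f$.}
Call $\psi:\bits^L\to\{-1,0,1\}$ a \emph{predictor} if, for some $i$, it has the form
\begin{equation}\label{eq:predictor}
\psi=\widehat C(b_1,\dots,b_{i-1},1,b_{i+1},\dots,b_M)-\widehat C(b_1,\dots,b_{i-1},0,b_{i+1},\dots,b_M),
\end{equation}
where each $b_j$ is a Boolean function of at most $\lambda/4$ of the $L$ variables.

\begin{lemma}\label{lemma:predictor}
Given $\mu:\bits^L\to\{0,\eta,2\eta,\dots,1\}$ with mean at least $\delta$, one can find in time $2^{O(G)}$ a predictor $\psi$ with $\E[\mu\varphi\psi]\ge2\eta$.
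\end{lemma}

\begin{proof}
Take a random seed and independent uniform numbers $\rho_1,\dots,\rho_M$ in $\{1,\dots,2/\eta\}$. To \emph{add noise at $i$} is to flip the bit $f(z_i)$ if $\rho_i\le\mu(z_i)/\eta$. Given the seed, this flip has probability $\mu(z_i)/2$. Let $p_i$ be the probability that $\widehat C$ accepts when noise is added at $1,\dots,i$. By assumption $p_0=0$.

Suppose noise is added everywhere. Given the seed, the $m$ block parities are independent. The bias of each is the product of $1-\mu(z_i)$ over its block, which is at most $\exp(-\sum\mu(z_i))$. By pairwise independence and Chebyshev's inequality, this sum is less than $\delta k/2$ with probability at most $4/(\delta k)$. Comparing the string of parities with a uniform string, we get
\[
p_M\ge2^{-5D}-m\left(\frac4{\delta k}+e^{-\delta k/2}\right)\ge2^{-5D-1}.
\]
Hence $p_i-p_{i-1}\ge\eta$ for some $i$.

For this $i$, let $b_j$ be the noisy bit when $j<i$ and the bit $f(z_j)$ when $j>i$, and define a random variable $\psi$ by \eqref{eq:predictor}. Flipping the $i$th bit changes the value of $\widehat C$ by $\varphi(z_i)\psi$. Thus
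\[
\E[\mu(z_i)\varphi(z_i)\psi]=2(p_i-p_{i-1})\ge2\eta .
\]
Without decreasing this expectation, fix $\rho_1,\dots,\rho_{i-1}$ one at a time, and then fix $\alpha$, $\beta$ and the bits of $\xi$ outside $I_i$. Now $z=z_i$ is uniform and differs from $\xi|_{I_i}$ by a constant. For $j\ne i$, the point $z_j$, and so the bit $b_j$, depends on at most $|I_i\cap I_j|\le\lambda/4$ bits of $z$. So $\psi$ has become the required predictor.

All the conditional expectations needed for these choices can be computed exactly. Given the seed and some of the $\rho_j$, the $m$ inputs of $C$ are independent bits with explicit rational probabilities. We sum over their $2^m=2^{O(G)}$ values and over the $2^{O(\ell)}$ seeds.
\end{proof}

\textbf{Step 4: approximating $f$.}
Let $\chi(t)=\min(1,\max(0,1-\eta t))$ and $\Psi(t)=\int_t^\infty\chi$. Then $\Psi\ge0$, $\Psi(0)=1/(2\eta)$, and
\[
\Psi(t+s)\le\Psi(t)-\chi(t)s+\eta/2\qquad\text{for }|s|\le1 .
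\]
Start with the function $\Sigma=0$ on $\bits^L$. While $\varphi\Sigma\le0$ on a proportion at least $\delta$ of the points, apply Lemma \ref{lemma:predictor} to $\mu=\chi(\varphi\Sigma)$ and add the resulting predictor to $\Sigma$. Each addition lowers $\E\,\Psi(\varphi\Sigma)$ by at least $\eta$, so there are at most $\eta^{-2}$ of them. At the end put $\tilde f=0$ where $\Sigma>0$ and $\tilde f=1$ elsewhere. Then $\tilde f$ differs from $f$ on a proportion less than $\delta$ of the points.

Store all the functions $b_j$ of all these predictors in one table $T'$. An address consists of the number of a predictor, the index $j$, and at most $\lambda/4$ arguments. Its length is at most
\[
2\log(1/\eta)+\log M+2+\lambda/4\le32D+\lambda/4\le\lambda/2 .
\]
Since $2^{O(D)}$ terms can be added in depth $O(D)$, the value $\tilde f(z)$ is given by a formula of depth $O(D)$ in the values of $T'$ at projections of $z$.

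\textbf{Step 5: recovering $T$ everywhere.}
The proportion of $p\in\F^d$ for which $\tilde f$ gives some bit of $P(p)$ wrongly is at most $6\delta\log h$. Fix $h^2$ distinct nonzero scalars $\tau\in\F$. For $w\in\bits^\lambda$ and a direction $t\in\F^d$, interpolation expresses $P(w)$ as a fixed linear combination of the values $P(w+\tau t)$. So $T(w)$ is a parity of certain bits $f(w+\tau t,i)$. Call the same parity of the bits $\tilde f(w+\tau t,i)$ the \emph{vote} of $t$ at $w$. For fixed $w$ and uniform $t$, each point $w+\tau t$ is uniform, so the vote is wrong with probability at most $6\delta h^2\log h\le1/10$.

We choose $3\lambda$ directions in turn. Let $\nu(w)$ be the number of wrong votes at $w$ so far. By averaging, we can always find a next direction that multiplies $\sum_w2^{\nu(w)}$ by at most $1.1$. In the end every $w$ satisfies
\[
\nu(w)\le\lambda+3\lambda\log 1.1<3\lambda/2,
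\]
so $T(w)$ is the majority of the votes. Each map $w\mapsto(w+\tau t,i)$ is a projection. Substituting the formula of Step 4 therefore gives \eqref{eq:compress}, with $\Phi$ of depth $O(D)$. The total time is $2^{O(G)}$.

\section{Proof of Proposition \ref{prop:cleanup}}

We may assume $Z>0$. The first part is a parallel form of factor refinement \cite{BDS}. Let $\mathcal A$ consist of $a$, $b$, $Z$ and the members of $R$. Call an integer $q>1$ \emph{clean} if every $z\in\mathcal A$ is a power of $q$ times an integer coprime to $q$.

Begin with the members of $R$ that exceed $1$, which we call \emph{pieces}. For each piece $q$ and each $z\in\mathcal A$ in parallel, remove from $z$ the largest power of $q$ dividing it, obtaining $z'$, and compute $e=\gcd(q,z'\bmod q)$. The last computation involves only short integers and is done sequentially. Always $e<q$. If $e>1$ for some $z$, replace $q$ by the two pieces $e$ and $q/e$; otherwise $q$ is clean. New pieces are at most half of the old one, so after $(\log n)^{O(1)}$ repetitions all pieces are clean.

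Any two pieces are now coprime or have the same prime factors. Indeed, attach to a prime $p$ the vector $(\operatorname{ord}_p z)_{z\in\mathcal A}$. All primes dividing a clean piece have proportional vectors. Conversely, a relation $\operatorname{ord}_{p'}=t\operatorname{ord}_p$ that holds on $\mathcal A$ is preserved by products, exact quotients and greatest common divisors, so it holds on every piece. The prime factors of a clean piece therefore form one full class of primes with proportional vectors.

Comparing pieces in pairs, we keep the first of each class. This leaves pairwise coprime clean integers $q_i$, whose product $Q$ has the same prime factors as the product of $R$. Let $\alpha_i$ and $\beta_i$ be the exponents of $q_i$ in $a$ and $b$, and let $Z_0$ be what remains of $Z$ when all powers of the $q_i$ are removed. By the hypothesis on $Z$,
\[
g=\gcd(a,b)=Z_0\prod_iq_i^{\min(\alpha_i,\beta_i)} .
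\]

Put $a'=a/g$, $b'=b/g$ and $S=Z/g=Aa'+Bb'$. Every prime factor of $S$ divides $Q$. Let $Q_1$ be the product of the $q_i$ with $\alpha_i\le\beta_i$, and let $Q_2=Q/Q_1$. Then $a'$ is coprime to $Q_1$ and $b'$ is coprime to $Q_2$, so $w=Q_2a'+Q_1b'$ is coprime to $Q$. An inverse of $w$ modulo $Q$ is
\[
w_0=\sum_i\frac Q{q_i}\Bigl((wQ/q_i)^{-1}\bmod q_i\Bigr),
\]
which requires only short inversions. The iteration $w_{j+1}=w_j(2-ww_j)\bmod S$ squares $1-ww_j$ modulo $S$. After $O(\log n)$ steps it gives integers $w^*$ and $t$ with $ww^*=1+tS$. Hence
\[
(Q_2w^*-tA)\,a+(Q_1w^*-tB)\,b=g .
\]

\section{Proof of Theorem \ref{thm:main}}

By Lemma \ref{lemma:program}, it is enough to give a program of cost $O(n\log D/\sqrt D)$, since this is the bound in the theorem.

\textbf{The table.}
We recall the plus-minus algorithm \cite{BK}. It acts on integers $x,y$ with $x$ odd, and on exponents $\alpha,\beta$ with $|x|\le2^\alpha$ and $|y|\le2^\beta$. If $y$ is even, a step halves $y$. If $y$ is odd, a step first interchanges $(x,\alpha)$ with $(y,\beta)$ in case $\beta<\alpha$, and then replaces $y$ by whichever of $(y\pm x)/4$ is an integer. In both cases $\beta$ is then lowered by $1$, and the two bounds remain true. Since $\alpha\ge0$, starting from $\alpha=\beta=n$ we have $y=0$ after $2n+1$ steps.

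Put $t=\lfloor\ell/5\rfloor$ and $\kappa=\beta-\alpha$. The operations performed in the next $t$ steps depend only on $x$ and $y$ modulo $4^t$ and on the point of $[-t,t]$ nearest to $\kappa$. Together they multiply $(x,y)$ by $4^{-t}$ times an integer matrix with entries of $O(t)$ bits, whose determinant is a power of $2$ up to sign. They replace $\kappa$ by $\pm\kappa$ plus an integer of size at most $t$. Let $T_0$ be the table that takes the two residues, the truncated $\kappa$ and an index, and returns the indicated bit of this matrix, sign and integer. It has $4t+O(\log\ell)$ variables, which we pad to $\ell$.

\textbf{The registers.}
The program holds a pair of integers $(x,y)$, an integer matrix $W$, a positive integer $\Omega$ and a list $R$. Throughout,
\begin{equation}\label{eq:invariant}
\Omega\binom xy=W\binom ab ,
\end{equation}
$\det W\ne0$, and every prime factor of $\Omega\det W$ divides a member of $R$. In particular $(x,y)\neq(0,0)$. Initially $(x,y)=(a,b)$, $W$ is the identity, $\Omega=1$, and $R$ consists of $2$ and the primes of $\Primes$. Whenever a rational matrix is applied to $(x,y)$, we update $W$ and $\Omega$ at cost $O(\log n)$. There will be $O(n)$ such matrices, each of $O(n)$ bits, so the registers have polynomial length.

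The program also holds a current table $T$, initially $T_0$, and the list $H(T)$. Setting all this up costs $O(\sqrt n)$.

\textbf{Phase 1: rounds.}
A round on the full numbers would cost $O(\log n)$, which is too much. Following Lehmer \cite{Lehmer}, we work in batches on short copies. Let $J=\lceil\log n\rceil$. A batch begins by reducing $x$ and $y$ modulo $(2^N\Pi)^J$, an integer of $2^{O(D)}$ bits. Up to $J$ times, it then examines all strings of $H(T)$ in parallel, selects the first that is good for the copies, and applies \eqref{eq:round} to the copies. Each such round costs $O(\ell)$. After $j$ rounds the copies agree, modulo $(2^N\Pi)^{J-j}$, with the result of the same rounds on $(x,y)$. So every selected string is good for the true pair.

The batch also accumulates the product of the matrices of its rounds. With denominators cleared, this product has entries of $O(\log^2n)$ bits. At the end of the batch we apply it to $(x,y)$, and append the absolute value of its determinant to $R$.

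If all $J$ rounds took place, we begin the next batch. Otherwise no string of $H(T)$ is good for the present pair $(x,y)$. We then find a shortest vector $v$ of its lattice $\Lambda$ by Gaussian reduction, in time $(\log n)^{O(1)}$, and distinguish two cases.

\emph{Case 1: at least half of the primes of $\Primes$ divide $v_1x+v_2y$.} Their product $S$ satisfies $\log S\ge D|\Primes|/2\ge2^{D-1}$. We have $v_1\ne0$, because $0<|v|<2^N$. Append $|v_1|$ to $R$ and replace $x$ by $(v_1x+v_2y)/S$. If the new $x$ is zero, interchange $x$ and $y$ and go to the final step. If not, reduce $y$ modulo $x$ and begin the next batch. In the latter event $\log\max(|x|,|y|)$ has dropped by at least $2^{D-1}-N/2-2\ge2^{D-2}$.

\emph{Case 2: fewer than half do.} By Theorem \ref{thm:density}, the formula that recognizes the strings good for $(x,y)$ is a test. It can be written down in time $2^{O(D)}$ from the residues of $x$ and $y$, and it rejects all of $H(T)$. Apply Theorem \ref{thm:compress}, record $\Phi$ and the projections, and replace $T$ by $T'$. If the new table has at least $128D$ variables, compute its list and begin the next batch. If not, go to Phase 2.

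We now add up the cost of Phase 1. The quantity $\max(|x|,|y|)$ starts below $2^n$, never increases, and stays at least $1$. So there are at most $2n/G$ rounds. Together with the overhead of the complete batches, they cost
\[
O(n\ell/G)=O(n\log D/\sqrt D).
\]
Case 1 occurs at most $1+n2^{2-D}$ times, and costs $(\log n)^{O(1)}$ each time, including the overhead of the interrupted batch. Case 2 halves the number of variables of $T$, so it occurs at most $\log\ell$ times, at cost $O(\sqrt n)$ each. These two contributions are negligible.

\textbf{Phase 2: table lookups.}
The current table now has fewer than $128D$ variables, so it has a formula of depth $O(D)$. Substituting it back through the recorded identities \eqref{eq:compress} gives a formula for $T_0$ of depth $O(D\log\ell)$. This takes time $2^{O(D\log\ell)}\le\sqrt n$.

Interchange $x$ and $y$ if $x=0$, and divide $x$ by the largest power of $2$ dividing it. Set $\kappa=0$ and perform at least $2n+1$ plus-minus steps, in batches of $tJ$ steps. A batch reduces $x$ and $y$ modulo $4^{tJ}$, makes $J$ successive lookups on these copies, and applies the product of the resulting matrices to $(x,y)$. A lookup evaluates the formula for $T_0$ at all output indices in parallel and then does arithmetic on integers of $(\log n)^{O(1)}$ bits. It costs $O(D\log\ell)$. The overhead of a batch is $O(\log n)=O(J)$. Hence Phase 2 costs
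\[
O\bigl((n/\ell)\,D\log\ell\bigr)=O(n\log D/\sqrt D).
\]

\textbf{The final step.}
However we arrive here, $y=0$ and $x\ne0$. Let $(A,B)$ be the first row of $W$, so that $Z=Aa+Bb=\Omega x$. If a prime $p$ divides no member of $R$, then $W/\Omega$ is invertible over the $p$-adic integers. By \eqref{eq:invariant}, $Z$ and $\gcd(a,b)$ are then divisible by the same power of $p$. Proposition \ref{prop:cleanup} therefore applies, and it gives the greatest common divisor and its B\'ezout coefficients at cost $(\log n)^{O(1)}$. \qed

\begin{thebibliography}{99}

\bibitem{AK} L. M. Adleman and K. Kompella, \emph{Using smoothness to achieve parallelism}, Proc. 20th ACM Symposium on Theory of Computing (1988), 528--538.

\bibitem{BFNW} L. Babai, L. Fortnow, N. Nisan and A. Wigderson, \emph{BPP has subexponential time simulations unless EXPTIME has publishable proofs}, Comput. Complexity \textbf{3} (1993), 307--318.

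\bibitem{BDS} E. Bach, J. Driscoll and J. Shallit, \emph{Factor refinement}, J. Algorithms \textbf{15} (1993), 199--222.

\bibitem{BCH} P. W. Beame, S. A. Cook and H. J. Hoover, \emph{Log depth circuits for division and related problems}, SIAM J. Comput. \textbf{15} (1986), 994--1003.

\bibitem{BGH} A. Borodin, J. von zur Gathen and J. Hopcroft, \emph{Fast parallel matrix and GCD computations}, Inform. and Control \textbf{52} (1982), 241--256.

\bibitem{BK} R. P. Brent and H. T. Kung, \emph{A systolic algorithm for integer GCD computation}, Proc. 7th IEEE Symposium on Computer Arithmetic (1985), 118--125.

\bibitem{CG} B. Chor and O. Goldreich, \emph{An improved parallel algorithm for integer GCD}, Algorithmica \textbf{5} (1990), 1--10.

\bibitem{GHR} R. Greenlaw, H. J. Hoover and W. L. Ruzzo, \emph{Limits to Parallel Computation: P-Completeness Theory}, Oxford University Press, 1995.

\bibitem{HAB} W. Hesse, E. Allender and D. A. M. Barrington, \emph{Uniform constant-depth threshold circuits for division and iterated multiplication}, J. Comput. System Sci. \textbf{65} (2002), 695--716.

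\bibitem{Impagliazzo} R. Impagliazzo, \emph{Hard-core distributions for somewhat hard problems}, Proc. 36th IEEE Symposium on Foundations of Computer Science (1995), 538--545.

\bibitem{ISW} R. Impagliazzo, R. Shaltiel and A. Wigderson, \emph{Reducing the seed length in the Nisan--Wigderson generator}, Combinatorica \textbf{26} (2006), 647--681.

\bibitem{IW97} R. Impagliazzo and A. Wigderson, \emph{P = BPP if E requires exponential circuits: derandomizing the XOR lemma}, Proc. 29th ACM Symposium on Theory of Computing (1997), 220--229.

\bibitem{IW98} R. Impagliazzo and A. Wigderson, \emph{Randomness vs time: derandomization under a uniform assumption}, J. Comput. System Sci. \textbf{63} (2001), 672--688.

\bibitem{KMR} R. Kannan, G. Miller and L. Rudolph, \emph{Sublinear parallel algorithm for computing the greatest common divisor of two integers}, SIAM J. Comput. \textbf{16} (1987), 7--16.

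\bibitem{Lehmer} D. H. Lehmer, \emph{Euclid's algorithm for large numbers}, Amer. Math. Monthly \textbf{45} (1938), 227--233.

\bibitem{NW} N. Nisan and A. Wigderson, \emph{Hardness vs randomness}, J. Comput. System Sci. \textbf{49} (1994), 149--167.

\bibitem{PRZ} E. Pyne, R. Raz and W. Zhan, \emph{Certified hardness vs.\ randomness for log-space}, Proc. 64th IEEE Symposium on Foundations of Computer Science (2023); arXiv:2303.16413.

\bibitem{Sedjelmaci} S. M. Sedjelmaci, \emph{A parallel extended GCD algorithm}, J. Discrete Algorithms \textbf{6} (2008), 526--538.

\bibitem{Sorenson94} J. Sorenson, \emph{Two fast GCD algorithms}, J. Algorithms \textbf{16} (1994), 110--144.

\bibitem{Sorenson10} J. P. Sorenson, \emph{A randomized sublinear time parallel GCD algorithm for the EREW PRAM}, Inform. Process. Lett. \textbf{110} (2010), 198--201; arXiv:0907.0718.

\bibitem{STV} M. Sudan, L. Trevisan and S. Vadhan, \emph{Pseudorandom generators without the XOR lemma}, J. Comput. System Sci. \textbf{62} (2001), 236--266.

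\end{thebibliography}

\end{document}
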